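\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{rem}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\JJ}{\mathcal J}
\newcommand{\NN}{\mathcal N}
\newcommand{\RR}{\mathcal R}
\newcommand{\VV}{\mathcal V}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Gram}{\operatorname{Gram}}

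\title{A multiplicative ergodic theorem for holomorphic bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove an analogue of the Oseledets theorem in which time is the complex plane or the
hyperbolic disc and the linear flow is replaced by the Cauchy--Riemann equation: an ergodic family of
Hermitian holomorphic bundles satisfying a logarithmic moment condition is asymptotically a direct sum
of line bundles of constant curvature. As an application we compute separately the two von Neumann
dimensions whose difference is given by Connes' Riemann--Roch theorem. This extends to quasi-periodic
and random bundles the slope formula for ranks of holomorphic bundles on noncommutative $2$-tori.
We also determine the exponents of bundles glued from independent pieces.
\end{abstract}
\maketitle

\centerline{\sc Introduction}

\medskip

Let $X$ be an elliptic curve and $\theta$ an irrational number. By \cite{PS} and \cite{P1}, one obtains
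the holomorphic bundles on the noncommutative torus $T_\theta$ from coherent sheaves on $X$ by cutting
the Harder--Narasimhan filtration at the slope $\theta$ and tilting. Thus, a bundle on $X$ with slopes
$\mu_1,\ldots,\mu_r$ gives two bundles on $T_\theta$, of ranks
\begin{equation}\label{ranks}
\sum_i(\mu_i-\theta)_+\quad\text{and}\quad\sum_i(\theta-\mu_i)_+,
\end{equation}
where $x_+=\max(x,0)$. The same cut describes holomorphic bundles on noncommutative toric orbifolds
(see \cite{P2}).

A bundle on $X$ is a periodic bundle on $\C$. For a quasi-periodic or random bundle the rotation algebra
is replaced by a twisted crossed product, for example, by a noncommutative torus of higher dimension.
Connes' index theorem \cite{C} still gives the difference of the two ranks, but there is no longer a compact
curve on which to compute each of them. In this paper we show that the filtration and the formulas
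\eqref{ranks} persist for all ergodic families with a moment condition, in every genus $\ge1$.
The reason is that the slopes are Lyapunov exponents of the Cauchy--Riemann equation.

Let $X=S/\Ga$ be a compact Riemann surface of genus $g\ge1$, where $S$ is $\C$ or the unit disc.
For $g=1$ we assume that the lattice $\Ga$ has covolume $1$. Set
$$\psi(z)=\pi|z|^2\ \text{ if }g=1,\qquad \psi(z)=-\frac{\log(1-|z|^2)}{g-1}\ \text{ if }g\ge2.$$
Then $dA=\frac{i}{2\pi}\partial\dbar\psi$ is the invariant area form for which $X$ has area $1$.
The function $\psi$ will play the role of time. We write $m_T(f)$ for the mean of $f$ over the circle $\psi=T$.
All bundles below are holomorphic and carry continuous Hermitian metrics. For a bundle $F$ on $S$ and $t\in\R$
let $F(t)$ be the same bundle with the metric multiplied by $e^{-t\psi}$. Choose a nowhere vanishing
holomorphic section $\xi$ of $\det F$ and set
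$$\phi_F=-\log|\xi|^2,\qquad \deg F=\limsup_{T\to\infty}\frac{m_T(\phi_F)}{T}.$$
The degree does not depend on $\xi$, and $\deg\OO(t)=t$.

Let $\Ga$ act ergodically on a standard probability space $\Omega$, preserving the measure.
A {\it stationary bundle} $E$ is a measurable family of bundles $(E_\om)_{\om\in\Omega}$ on $S$ together with
holomorphic isometries $j_\ga:E_\om\to E_{\ga\om}$ covering the elements $\ga\in\Ga$.
Let $B(a)$ be the metric ball of some fixed radius around $a\in S$, and let
$$\delta_\om(a)=\inf_e\ \sup_{B(a)}\|\log\Gram(e)\|,$$
where $e$ runs over holomorphic frames of $E_\om$ on $B(a)$. Fix a relatively compact fundamental domain $Q$
for $\Ga$. We call $E$ {\it integrable} if $\sup_Q\delta_\om\in L^p(\Omega)$, where $p=1$ if $g=1$, and $p$ is
some number $>1$ if $g\ge2$. This is the counterpart of the condition $\log^+\|A^{\pm1}\|\in L^1$ in the
Oseledets theorem \cite{O}. It holds for the operators $\dbar+A_\om$ with a bounded stationary matrix
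potential. It also holds for leafwise holomorphic bundles on compact $\C$-spaces and on compact hyperbolic
laminations with an ergodic invariant measure (pass to the universal covers of the leaves and restrict the action of
$\C$ or $\mathrm{PSL}_2(\R)$ to a suitable lattice).

Our main result is the following theorem.

\begin{thm}\label{mainthm}
Let $E$ be an integrable stationary bundle of rank $r$. There exist unique real numbers
$\mu_1\ge\ldots\ge\mu_r$ such that for almost every $\om$ one has $\deg E_\om=\sum\mu_i$, and $E_\om$ has
global holomorphic sections $s_1,\ldots,s_r$ for which the Gram matrix $G$ of the sections
$e^{\mu_i\psi/2}s_i$ satisfies
\begin{equation}\label{gram}
m_T(\|\log G\|)=o(T).
\end{equation}
Furthermore, the following holds almost surely.

\noindent
(i) If $\mu_k>\mu_{k+1}$ then the subbundle $E^k_\om$ generically spanned by $s_1,\ldots,s_k$ is determined by
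the restriction of $E_\om$ to the complement of any compact set. These subbundles are stationary.

\noindent
(ii) Every holomorphic subbundle $F\subset E_\om$ of rank $k$ satisfies $\deg F\le\mu_1+\ldots+\mu_k$.
If $\mu_k>\mu_{k+1}$ then equality holds exactly for $F=E^k_\om$.

\noindent
(iii) For $g=1$ one can choose the $s_i$ so that $\log|s_i(z)|^2\le-\pi\mu_i|z|^2+o(|z|^2)$ uniformly.
\end{thm}

We call the $\mu_i$ the {\it exponents} of $E$. Thus, $E_\om$ is isomorphic to $\bigoplus\OO(\mu_i)$ up to
subexponential distortion in the mean. One can also recover the exponents as growth rates of
individual vectors, with $(E^k)$ as the Oseledets flag (see Corollary \ref{vector-cor}).

Let $h^0(E)$ be the von Neumann dimension of the space of square integrable holomorphic sections, i.e., the mean
density of the Bergman kernel. Let $h^1(E)=h^0(E^*\otimes K_S)$ be the dimension of the reduced
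$L^2$-cohomology in degree $1$, where $K_S$ is the canonical bundle.

\begin{thm}\label{dim-thm}
For an integrable stationary bundle $E$ and every $\theta\in\R$ one has
$$h^0(E(-\theta))=\sum_i(\mu_i-\theta+1-g)_+,\qquad h^1(E(-\theta))=\sum_i(\theta-\mu_i+g-1)_+.$$
\end{thm}

For a pull-back from an elliptic curve this gives \eqref{ranks}. In general the difference of the two formulas is the
Riemann--Roch formula. For $\dbar+A_\om$ on the plane we get the density of zero modes of the Dirac
operator in a nonabelian ergodic gauge field, as a function of an added constant magnetic field. Zero modes
for scalar fields are the subject of the Aharonov--Casher theorem \cite{AC} and its extensions (see
\cite{BER} for the almost periodic case).

For bundles glued from independent pieces the exponents can be computed on $X$.
Let $U\subset X$ be a closed disc and $(Y,\nu)$ a standard probability space. Let $(V_y)_{y\in Y}$ be a measurable
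family of bundles on $X$, all identified over $X\setminus U$ with one bundle $V$. Pull $V$ back to $S$ and fill
in the lifts of $U$ using independent parameters $y$ with law $\nu$. This gives a stationary bundle $E$ over
$\Omega=Y^\Ga$. We say that a subbundle $W\subset V$ is {\it common} if it extends to a subbundle
$W_y\subset V_y$ for almost every $y$.

\begin{thm}\label{iid-thm}
Assume that this bundle $E$ is integrable (e.g., $Y$ is finite). Then the polygon through the points
$(k,\mu_1+\ldots+\mu_k)$, $0\le k\le r$, is the graph of the least concave function lying above the points
$$\Bigl(\rk W,\ \int_Y\deg W_y\,d\nu(y)\Bigr),$$
where $W$ runs over common subbundles. In particular, all exponents are equal if almost every $V_y$ is
semistable, or if there is no common subbundle other than $0$ and $V$.
\end{thm}

This is a counterpart of the Furstenberg--Kifer theorem \cite{FK} on products of independent matrices.
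Note that in complex time irreducibility makes the exponents coincide.
As an example we find the exact threshold for a random uniqueness problem in the vector-valued Fock space
(Corollary \ref{fock-cor}).

Lyapunov exponents of {\it flat} bundles along geodesics or Brownian paths, and their relation to degrees of
subbundles, are studied in \cite{N}, \cite{EKMZ} and \cite{DD}. There time is real and there is a parallel transport,
which a holomorphic structure does not provide. The closest work known to us is \cite[Section 3]{B}, where a slope
filtration for bundles along a stationary entire curve is used to constrain stationary sections. The main content of
Theorem \ref{mainthm} goes in the opposite direction: every slope is attained by sections. As far as we know, the
three theorems are new. They are measure-theoretic, and we do not assert that $\dbar$ has closed range or that
its kernel comes from a projective module over a smooth algebra.

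The proof of Theorem \ref{mainthm} has two parts. In Section \ref{L2-sec} we define the exponents as the values of the
twist at which square integrable sections begin to span a larger subbundle, and compare them with the exponents of
the dual bundle. In Section \ref{growth-sec} we deduce from Jensen's formula that their sum is the degree.
Several ideas come from elsewhere. The definition imitates successive minima in Arakelov geometry
(see \cite[Section 4.3]{CM}). Division by a $\sigma$-function is standard in the theory of Fock spaces (see \cite{SW}),
and Proposition \ref{twist-prop} resembles the formula of \cite{BPS} for the derivative of a continuous rank function.
The use of von Neumann dimension follows \cite{A}, \cite{C} and, for infinite divisors, \cite{Sh}.

\section{Square integrable sections of stationary bundles}\label{L2-sec}

\subsection{Generalities on stationary bundles}

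Every holomorphic bundle on $S$ is trivial. So we write $E_\om=S\times\C^r$ with a metric $H_\om(z)$, measurable
in $\om$, and take $\phi_E=-\log\det H$. (For a family given by measurable transition functions such trivializations
exist by the measurable selection theorem.) We usually omit $\om$ from the notation.

No cocycle condition is imposed on the $j_\ga$. Since $\psi\circ\ga-\psi$ is harmonic, $\OO(t)$ is stationary for every
real $t$, with the $j_\ga$ unique up to constants of modulus one. Note that $K_S\simeq\OO(2g-2)$.
Integrability is preserved by duals and tensor products, and by decreasing the radius of the balls $B(a)$.
We choose this radius so that for every $a$ the closures of the balls $B(\ga a)$, $\ga\in\Ga$, are disjoint.

A measurable family of continuous functions $c_\om$ on $S$ is {\it stationary} if $c_{\ga\om}(\ga z)=c_\om(z)$.
We call it {\it tame} if, in addition, $\sup_Q|c|\in L^p(\Omega)$. Set $\langle c\rangle=\EE\int_Qc\,dA$.
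Let $b_T(f)$ be the mean of $f$ over the disc $\psi\le T$ with respect to $dA$, and define the operator $\Box$ by
$\frac{i}{2\pi}\partial\dbar f=(\Box f)\,dA$. For smooth $f$ Green's formula gives
\begin{equation}\label{green}
\frac{d}{dT}m_T(f)=b_T(\Box f).
\end{equation}

\begin{lem}\label{erg-lem}
If $c$ is tame then almost surely $b_T(c)\to\langle c\rangle$ and $m_T(|c|)=o(T)$. For $g=1$ one also has
$c(z)=o(|z|^2)$.
\end{lem}

\begin{proof}
We can assume that $c\ge0$. Let $\mathcal G$ be $\C$ or $\mathrm{PSL}_2(\R)$. In an ergodic probability preserving action
of $\mathcal G$, the averages of an $L^p$-function over the sets $\{x\in\mathcal G:\psi(x\cdot0)\le T\}$ converge almost
everywhere to its integral. This is proved in \cite{W} for $\C$ and $p=1$, and in \cite{MNS} for
$\mathrm{PSL}_2(\R)$ and $p>1$. Apply it to the function $c_\om(x\cdot0)$ on $\Ga\backslash(\mathcal G\times\Omega)$. We get that
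almost surely the means of $c$ over large balls converge to $\langle c\rangle$ for almost every center. A ball around $0$
lies between two balls with such a center whose areas have ratio arbitrarily close to $1$. Hence,
$b_T(c)\to\langle c\rangle$.

For $g=1$ the Borel--Cantelli lemma gives $\sup_{\ga Q}c=o(|\ga|^2)$. For $g\ge2$ an annulus of fixed width along the
boundary occupies a definite proportion of a large disc. So $m_T(c)\le Cb_T(\tilde c)=O(1)$, where $\tilde c$ is the tame
function $\tilde c(z)=\sup_{B(z)}c$.
\end{proof}

From now on $E$ is an integrable stationary bundle of rank $r$. Take a continuous compactly supported function
$\chi\ge0$ equal to $1$ on $\bigcup_{a\in Q}B(a)$ and set
$$w(z)=1+\sum_{\ga}\chi(\ga^{-1}z)\sup_{\ga Q}\delta.$$
This function is tame. On every ball $B(a)$ the bundle $E(t)$ has a holomorphic frame $e$ with
\begin{equation}\label{frame}
\|\log\Gram(e)\|\le C|t|+\inf_{B(a)}w.
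\end{equation}
In this section constants $C$ do not depend on $\om$ or on points of $S$.

Let $f\mapsto f*\kappa$ be the invariant convolution with a smooth radial kernel $\kappa\ge0$ of mass $1$,
compactly supported in $B(0)$. It commutes with $\Box$ and fixes harmonic functions. So for a stationary subbundle
$F\subset E$ the function $c_F=\Box(\phi_F*\kappa)$ is well defined and stationary.

\begin{lem}\label{deg-lem}
(i) Almost surely $m_T(\phi_E)/T$ converges to the finite constant $\langle c_E\rangle$, which we denote by $\deg E$.

\noindent
(ii) For a stationary subbundle $F\subset E$ one has $c_F\le Cw$, and almost surely
$$\liminf m_T(\phi_F)/T\le\langle c_F\rangle\le\limsup m_T(\phi_F)/T.$$
\end{lem}

\begin{proof}
(i) By \eqref{frame}, on $B(a)$ the function $\phi_E$ is within $rw(a)$ of a harmonic function. Hence, $c_E$ and
$\phi_E-\phi_E*\kappa$ are tame. It remains to apply \eqref{green} and Lemma \ref{erg-lem}.

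\noindent
(ii) Similarly, $\phi_F$ is within $rw(a)$ of a superharmonic function on $B(a)$, so $c_F\le Cw$. Thus,
Lemma \ref{erg-lem} applies to $\max(c_F,-M)$ for every $M$. If $\langle c_F\rangle=-\infty$, it follows that
$b_T(c_F)\to-\infty$ almost surely. Otherwise $b_T(c_F)\to\langle c_F\rangle$ in $L^1(\Omega)$, because
$\EE\,b_T(|c|)\le C\langle|c|\rangle$ for every stationary $c$ and $T\ge1$. In both cases \eqref{green} shows that
$m_T(\phi_F*\kappa)/T\to\langle c_F\rangle$ almost surely along a sequence of values of $T$. But $m_T(\phi_F*\kappa)$ is
an average of the numbers $m_\tau(\phi_F)$ with $\tau=T+O(\sqrt T)$.
\end{proof}

\subsection{Von Neumann dimension and a finiteness lemma}

Let $F$ be a stationary bundle, and let $\Ga'\subset\Ga$ be a subgroup of finite index $n$ with a fundamental domain $Q'$.
By a {\it module} we mean a measurable family $\KK$ of closed subspaces of $L^2(S,F_\om)$ preserved by the $j_\ga$ with
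$\ga\in\Ga'$. If $\Pi$ is the orthogonal projection onto $\KK$, we set
$$\dim\KK=\frac1n\,\EE\,\tr(1_{Q'}\Pi1_{Q'}).$$
This number does not depend on $Q'$ and does not change when $\Ga'$ is decreased. It is additive for countable
orthogonal sums and vanishes only if $\KK=0$ almost surely. Let $\Phi:\KK\to\KK'$ be a measurable family of closed densely
defined operators commuting with the $j_\ga$, $\ga\in\Ga'$, up to constants of modulus one. Then
\begin{equation}\label{nullity}
\dim\KK=\dim\ker\Phi+\dim\overline{\im\Phi}.
\end{equation}
Indeed, for the partial isometry $u$ in the polar decomposition of $\Phi$ the Hilbert--Schmidt norms satisfy
$\EE\|1_{\ga Q'}u1_{Q'}\|_2^2=\EE\|1_{Q'}u1_{\ga^{-1}Q'}\|_2^2$. Summing over $\ga\in\Ga'$ we see that the initial and
final spaces of $u$ have the same dimension. The spaces of holomorphic sections and the graph of $\dbar$ are
cut out by countably many test sections, so they, and the modules built from them below, are measurable.

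Now let $F$ be one of the twists $E(t)$. Let $\zeta$ be a conformal map of $B(a)$ onto the unit disc with
$\zeta(a)=0$, and set $B'(a)=\{|\zeta|<1/2\}$. In the Hilbert space of square integrable holomorphic sections of $F$ on
$B(a)$, let $J_k(a)$ be the orthogonal complement of the sections vanishing at $a$ to order $\ge k$. It has dimension $rk$,
and we view it as a subspace of $L^2(S,F)$. If a holomorphic section $s$ vanishes at $a$ to order $\ge k\ge1$ then its Taylor
expansion in the frame \eqref{frame} gives the following bound for $L^2$-norms:
\begin{equation}\label{schwarz}
\|s\|_{B'(a)}\le\|s/\zeta\|_{B'(a)}\le Ce^{w(a)}2^{-k}\|s\|_{B(a)}.
\end{equation}
Thus, a distortion $e^w$ is compensated by $O(w)$ linear conditions. This is why a logarithmic moment condition suffices.

Let $D=e^w\dbar$, viewed as a closed operator with maximal domain from $L^2(S,F)$ to square integrable $F$-valued
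$(0,1)$-forms. Its kernel is the module $\HH(F)$ of square integrable holomorphic sections, and $h^0(F)=\dim\HH(F)$.

\begin{lem}\label{fin-lem}
One has $h^0(F)<\infty$. For every $\eta>0$ there is an orthogonal decomposition into modules
$\overline{\im D}=\RR\oplus\RR'$ with $\RR\subset\im D$ and $\dim\RR'<\eta$.
\end{lem}

\begin{proof}
Choose $a_1,\ldots,a_N$ such that the balls $B'(a)$ with $a\in\bigcup_i\Ga a_i$ cover $S$. For these points set
$k(a)=\lceil2w(a)\rceil+k_0$. Let $s$ be in the domain of $D$ and orthogonal to all the spaces $J_{k(a)}(a)$. Then the
orthogonal projection $s_a$ of $s|_{B(a)}$ onto holomorphic sections vanishes at $a$ to order $\ge k(a)$. Solving the
$\dbar$-equation on $B(a)$ in the frame \eqref{frame} we get $\|s-s_a\|_{B(a)}\le C\|Ds\|_{B(a)}$. Hence, by
\eqref{schwarz},
$$\|s\|_{B'(a)}\le C2^{-k_0}\|s\|_{B(a)}+C\|Ds\|_{B(a)},$$
with $C$ independent of $k_0$. Squaring, summing over $a$ and taking $k_0$ large we obtain $\|Ds\|\ge2c\|s\|$ with a
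constant $c>0$.

It follows that the spectral subspace of $|D|$ for $[0,c]$ is mapped injectively, by orthogonal projections, to the direct sum
of the $N$ modules $\bigoplus_{a\in\Ga a_i}J_{k(a)}(a)$. So its dimension is at most $r\sum_i\EE\,k(a_i)<\infty$.
In particular, $h^0(F)<\infty$, and the spectral subspace for $(0,c')$ has dimension $<\eta$ if $c'$ is small.
Write $D=u|D|$, and let $\RR$ and $\RR'$ be the images under $u$ of the spectral subspaces for $[c',\infty)$ and $(0,c')$.
\end{proof}

\subsection{Twisting by a divisor}\label{twist-sec}

For $t\in\R$ set
$$\HH_t=\HH(E(g-1-t)),\qquad h(t)=\dim\HH_t.$$
We regard all the $\HH_t$ as spaces of holomorphic sections of $E$. Since $\psi\ge0$, for $t<t'$ we have an
inclusion $\HH_{t'}\subset\HH_t$ of norm $\le1$ (which does not commute with the $j_\ga$).
Let $\rho(t)$ be the maximal rank of the evaluation maps $\HH_t\to E_z$, $z\in S$. The maximum is attained outside a
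discrete set of points $z$, and is almost surely constant by ergodicity. The function $\rho$ is nonincreasing.
We define
\begin{equation}\label{mu-def}
\mu_i=\sup\{t:\rho(t)\ge i\}\in[-\infty,\infty],\qquad i=1,\ldots,r,
\end{equation}
and put $\mu_{r+1}=-\infty$. If $t$ differs from all the $\mu_i$ then $\rho(t)=\#\{i:\mu_i>t\}$.

Fix $t$ and $\eps=1/n$, where $n$ is a positive integer, and set $F=E(g-1-t)$. Thus, $\HH_t=\HH(F)$ and
$\HH_{t+\eps}=\HH(F(-\eps))$. Since $\Ga$ surjects onto $\Z$, it has a subgroup $\Ga'$ of index $n$. By Fubini's theorem we can
choose $a\in S$ so that almost surely the evaluation of $\HH_{t+\eps}$ has rank $\rho(t+\eps)$ at every point of
$Z=\Ga'a$.

The line bundle of degree one on $S/\Ga'$ associated with the point $a$ has a metric with curvature form $\eps\,dA$. Pulling
back its canonical section we get a holomorphic section $\sigma$ of $\OO(\eps)$ with divisor $Z$ and with
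$\Ga'$-invariant pointwise norm. This norm is bounded, is comparable to $|\zeta|$ on the balls $B(b)$, $b\in Z$, and is
bounded below outside the balls $B'(b)$.

Let $P$ be the orthogonal projection of $L^2(S,F)$ onto the module $\JJ=\bigoplus_{b\in Z}J_1(b)$. We identify $J_1(b)$ with
$F_b$ by evaluation at $b$, so that $Ps=(s(b))_{b\in Z}$ for $s\in\HH_t$. A submodule of the form $\bigoplus_bM_b$, where
$M_b\subset J_1(b)$, has dimension $\eps\,\EE\dim_\C M_a$. In particular,
\begin{equation}\label{eval}
\dim\overline{P\HH_t}\le\eps\rho(t).
\end{equation}

\begin{prop}\label{twist-prop}
Let $\KK$ be the closed linear span in $\HH_t$ of the subspaces $z^k\HH_{t+\eps}$, $k\ge0$. Then $\KK$ is a module, and
$$h(t+\eps)+\eps\rho(t+\eps)\le\dim\KK\le h(t)\le h(t+\eps)+\eps\rho(t).$$
\end{prop}

\begin{proof}
Polynomials are bounded sections of $\OO(\eps)$. Conversely, let $f$ be any holomorphic function with
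$|f|^2\le Ce^{\eps\psi}$. The Fej\'er means of its Taylor series are polynomials converging to $f$ pointwise, and they
satisfy the same bound since $\psi$ is radial. By dominated convergence, $f\HH_{t+\eps}\subset\KK$. Thus, $\KK$ is the closed
span of the products of $\HH_{t+\eps}$ with all bounded holomorphic sections of $\OO(\eps)$. Hence, it is a module.

The kernel of $P|_\KK$ contains $\sigma\HH_{t+\eps}$, so its dimension is at least $h(t+\eps)$. For $b\in Z$ the
sections in $\frac{\sigma}{z-b}\HH_{t+\eps}\subset\KK$ vanish on $Z\setminus\{b\}$, and their values at $b$ form a
space of dimension $\rho(t+\eps)$. Therefore, $\dim\overline{P\KK}\ge\eps\rho(t+\eps)$. The first inequality now follows
from \eqref{nullity}, and the second is clear.

Let $\NN=\ker(P|_{\HH_t})$. In view of \eqref{eval}, it remains to show that $\dim\NN\le h(t+\eps)$. Let
$\NN_M\subset\NN$ consist of the sections that vanish to order $\ge\lceil2w(b)\rceil$ at every $b\in Z$ with $w(b)>M$.
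By \eqref{schwarz}, division by $\sigma$ is a bounded injective operator $\NN_M\to\HH_{t+\eps}$. On the other hand, $\NN_M$
is the kernel of the projection of $\NN$ to the sum of the spaces $J_{\lceil2w(b)\rceil}(b)$ over these points $b$. Hence,
$$\dim\NN\le h(t+\eps)+\eps r\,\EE\bigl(\lceil2w(a)\rceil1_{w(a)>M}\bigr),$$
and the last term tends to $0$ as $M\to\infty$.
\end{proof}

\begin{cor}\label{twist-cor}
(i) One has $\mu_1<\infty$, and $h(t)=\sum_i(\mu_i-t)_+$ for all $t\in\R$.

\noindent
(ii) If $\mu_{k+1}<t<\mu_k$ then almost surely $\bigcap_{t'<\mu_k}\HH_{t'}$ is dense in $\HH_t$.
\end{cor}

\begin{proof}
(i) By Proposition \ref{twist-prop}, the difference $h(t)-h(t+1)$ lies between the lower and upper Riemann sums with step
$1/n$ for $\int_t^{t+1}\rho$. Hence, $h(t)=\int_t^{t+N}\rho+h(t+N)$ for every positive integer $N$. Since $h(t)$ is
finite, $\rho$ vanishes for large arguments, and then so does $h$. Thus, $h(t)=\int_t^\infty\rho$.

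\noindent
(ii) If $t$ and $t+\eps$ lie in $(\mu_{k+1},\mu_k)$ then all inequalities in Proposition \ref{twist-prop} are equalities,
so $\KK=\HH_t$ almost surely. Note that $z^j\HH_{t+\eps}\subset\HH_{t'}$ for all $j$ and all $t'<t+\eps$. Proceeding in small
steps we see that $\HH_{t'}$ is almost surely dense in $\HH_t$ whenever $\mu_{k+1}<t<t'<\mu_k$. Now choose
$t=t_1<t_2<\ldots$ converging to $\mu_k$. Given $f_1\in\HH_t$ and $\eta>0$, choose successively $f_{j+1}\in\HH_{t_{j+1}}$ within
$2^{-j}\eta$ of $f_j$ in the norm of $\HH_{t_j}$. This sequence converges in every $\HH_{t_j}$, and its limit is within $\eta$
of $f_1$ in $\HH_t$.
\end{proof}

\subsection{Duality}

So far we have not shown that $E$ has any square integrable sections after a twist. They are produced by the next
proposition. Let $E'$ be the bundle $E^*$ with the dual metric multiplied by $e^{-2w}$. It is integrable, and
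$\deg E'=-\deg E$ by Lemma \ref{erg-lem}. We write $\HH'_t$, $\rho'$ and $\mu'_i$ for the corresponding objects.

\begin{prop}\label{dual-prop}
For all $t\in\R$ and $\eps=1/n$ one has $\rho(t)+\rho'(-t-\eps)\ge r$. Consequently, all the $\mu_i$ and $\mu_i'$ are finite, and
\begin{equation}\label{dual-ineq}
\mu_i+\mu'_{r+1-i}\ge0.
\end{equation}
\end{prop}

\begin{proof}
We keep the notation of section \ref{twist-sec} and consider the operator $D=e^w\dbar$ for the bundle $F(-\eps)$.
Let $\beta$ be orthogonal to $\im D$. Define an $F(-\eps)^*$-valued $(1,0)$-form $\xi$ by
$\langle e^w\alpha,\beta\rangle=\int_S\xi\wedge\alpha$ for compactly supported $\alpha$. Then $e^{-w}\xi$ is square integrable.
Also, $\xi$ is holomorphic, since the integral vanishes when $\alpha$ is the $\dbar$ of a test section. As
$F(-\eps)^*\otimes K_S=E^*(g-1+t+\eps)$, this means that $\xi\in\HH'_{-t-\eps}$.

For $b\in Z$ let $V_b\subset J_1(b)\simeq F_b$ be the annihilator of the values of $\HH'_{-t-\eps}$ at $b$. The module
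$\VV=\bigoplus_bV_b\subset\JJ$ has dimension at least $\eps(r-\rho'(-t-\eps))$. Let $\VV_M\subset\VV$ be the sum over those $b$
for which $\sup_{B(b)}w\le M$. Let $\chi_b$ be a fixed smooth function of $|\zeta|$, compactly supported in $B(b)$ and equal
to $1$ on $B'(b)$. For $u=(u_b)\in\VV_M$ set
$$\tilde u=\sum_b\chi_bu_b,\qquad \Phi u=e^w\sigma^{-1}\dbar\tilde u.$$
Then $\Phi$ is a bounded operator from $\VV_M$ to the target of $D$. For $\beta$ and $\xi$ as above the form
$\xi(u_b)/\sigma$ is holomorphic on $B(b)$, because $\xi(u_b)$ vanishes at $b$. By Stokes' theorem,
$$\langle\Phi u,\beta\rangle=\sum_b\int\frac{\xi(u_b)}{\sigma}\wedge\dbar\chi_b=0.$$
Thus, $\Phi\VV_M\subset\overline{\im D}$.

Write $\overline{\im D}=\RR\oplus\RR'$ as in Lemma \ref{fin-lem}. By \eqref{nullity}, the module $\Phi^{-1}(\RR)\subset\VV_M$ has
dimension $>\dim\VV_M-\eta$. For $u$ in this module we have $\Phi u=Dv$ for some square integrable section $v$ of $F(-\eps)$.
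Then $s=\tilde u-\sigma v$ belongs to $\HH_t$. Since $v$ is holomorphic near $Z$, we have $Ps=u$. Hence,
$\Phi^{-1}(\RR)\subset P\HH_t$. Letting $\eta\to0$ and $M\to\infty$ and using \eqref{eval}, we get
$$\eps(r-\rho'(-t-\eps))\le\dim\VV\le\eps\rho(t),$$
which is the first assertion.

If $t>\mu_i$ then $\rho(t)\le i-1$, so $\rho'(-t-\eps)\ge r+1-i$, and $\mu'_{r+1-i}\ge-t-\eps$. By Corollary
\ref{twist-cor}(i), none of the $\mu_i$, $\mu'_i$ equals $+\infty$. It follows that none of them equals $-\infty$ and that
\eqref{dual-ineq} holds.
\end{proof}

\section{Growth of sections and the Harder--Narasimhan filtration}\label{growth-sec}

\subsection{Regular systems of sections}

In this subsection $E$ is a single bundle $S\times\C^r$ with a metric $H$. Let $s_1,\ldots,s_r$ be holomorphic sections whose
determinant $\Delta$ is not identically zero, and let $\la_1\ge\ldots\ge\la_r$ be real numbers. The Gram matrix $G$ of the sections
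$e^{\la_i\psi/2}s_i$ satisfies
\begin{equation}\label{det-eq}
\log\det G=\log|\Delta|^2-\phi_E+\psi\sum\la_i.
\end{equation}

\begin{defi}
We call $(s_i)$ a {\it regular system} with exponents $(\la_i)$ if $m_T(\|\log G\|)=o(T)$ and $m_T(\log|\Delta|)=o(T)$.
\end{defi}

Assume that $m_T(\phi_E)/T$ converges and the first condition holds. Then by \eqref{det-eq} the second condition is equivalent
to $\sum\la_i=\deg E$.

\begin{lem}\label{reg-lem}
Let $(s_i)$ be a regular system, and let $E^k$ be the subbundle generically spanned by $s_1,\ldots,s_k$.

\noindent
(i) For $t\in\R$ consider the holomorphic sections $s$, defined outside some compact disc, such that
$\limsup m_T(\log|s|^2)/T<-t$. They generically span $E^k$, where $k=\#\{i:\la_i>t\}$.

\noindent
(ii) One has $m_T(\phi_{E^k})/T\to\la_1+\ldots+\la_k$. Every subbundle $F\ne E^k$ of rank $k$ satisfies
$\deg F\le\la_1+\ldots+\la_{k-1}+\la_{k+1}$.
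\end{lem}

\begin{proof}
For a subset $I\subset\{1,\ldots,r\}$ set $s_I=\bigwedge_{i\in I}s_i$ and $\la_I=\sum_{i\in I}\la_i$. Let $\xi$ be a holomorphic
section of $\Lambda^kE$ outside a compact disc. Write $\xi=\sum f_Is_I$ with meromorphic coefficients. We claim that
\begin{equation}\label{lower}
m_T(\log|\xi|^2)\ge-\la_IT-o(T)\quad\text{whenever }f_I\ne0.
\end{equation}
Indeed, we have $\log|\xi|^2\ge\log|f_I|^2-\la_I\psi-k\|\log G\|$. The function $f_I\Delta$ is, up to sign, the exterior product of
$\xi$ with the $s_i$, $i\notin I$, so it is holomorphic. Hence, the circle mean of $\log|f_I\Delta|$ is a finite convex function of
$\log|z|$. It is therefore bounded below by an affine function of $\log|z|$, which is $o(T)$. Since
$m_T(\log|\Delta|)=o(T)$, the claim follows.

Now (i) follows from \eqref{lower} for $k=1$ and from $m_T(\log|s_i|^2)=-\la_iT+o(T)$. To prove (ii) let $\xi$ be a nowhere
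vanishing section of $\det F$. If $F\ne E^k$ then $f_I\ne0$ for some $I\ne\{1,\ldots,k\}$, and \eqref{lower} gives the
required bound. If $F=E^k$ and $I=\{1,\ldots,k\}$ then $s_I=f\xi$ with $f\neq0$ holomorphic on $S$. Since $m_T(\log|f|)$ is
nondecreasing, the inequality opposite to \eqref{lower} also holds.
\end{proof}

\subsection{Proof of Theorem \ref{mainthm}}\label{proof-sec}

Define the $\mu_i$ by \eqref{mu-def}. They are finite by Proposition \ref{dual-prop}. By Corollary \ref{twist-cor}(ii),
almost surely we can choose generically independent sections $s_1,\ldots,s_r$ with
\begin{equation}\label{choice}
s_i\in\bigcap_{t<\mu_i}\HH_t.
\end{equation}
We will show that any such choice is a regular system with exponents $(\mu_i)$.

Let $s\in\HH_t$ and $u=|s|^2e^{t\psi}$, so that $\int_Sue^{-(g-1)\psi}dA<\infty$. The mean value inequality in the frame
\eqref{frame} gives
\begin{equation}\label{mean-value}
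e^{-2w(z)}u(z)\le Ce^{(g-1)\psi(z)}\int_{B(z)}ue^{-(g-1)\psi}dA.
\end{equation}
For $T\ge1$ the proportion of the circle $\psi=T$ contained in any ball $B(a)$ is at most $Ce^{-(g-1)T}$. (For $g\ge2$ the
Euclidean diameter of such a ball is comparable to $1-|a|^2$.) Hence, averaging \eqref{mean-value} we get
$m_T(e^{-2w}u)=O(1)$. Since $\log^+u\le2w+e^{-2w}u$, Lemma \ref{erg-lem} shows that $m_T(\log^+u)=o(T)$. Applying this to
$s_i$ and letting $t\to\mu_i$ we obtain
\begin{equation}\label{upper}
m_T(\log^+\|G\|)=o(T).
\end{equation}
For $g=1$ the right-hand side of \eqref{mean-value} is bounded and $w=o(|z|^2)$, which gives (iii).

The mean $m_T(\log|\Delta|)$ is nondecreasing in $T$. So \eqref{det-eq} and Lemma \ref{deg-lem}(i) give
\begin{equation}\label{det-lower}
m_T(\log\det G)\ge\Bigl(\sum\mu_i-\deg E\Bigr)T-o(T).
\end{equation}
Comparing with \eqref{upper} we find that $\sum\mu_i\le\deg E$. The same argument for $E'$ gives $\sum\mu'_i\le-\deg E$.
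On the other hand, $\sum\mu_i+\sum\mu'_i\ge0$ by \eqref{dual-ineq}. Therefore, all these inequalities are equalities:
\begin{equation}\label{sum}
\sum\mu_i=\deg E,\qquad\mu'_{r+1-i}=-\mu_i.
\end{equation}
Every positive definite $r\times r$ matrix satisfies
\begin{equation}\label{matrix}
\|\log G\|\le(r+1)\log^+\|G\|-\log\det G.
\end{equation}
Hence, \eqref{upper}, \eqref{det-lower} and \eqref{sum} imply \eqref{gram}, and $(s_i)$ is a regular system.

By Lemma \ref{reg-lem}(i), the exponents of a regular system, as well as the subbundles $E^k$ with $\mu_k>\mu_{k+1}$, are
determined by the restriction of $E_\om$ to the complement of any compact set. In particular, the $\mu_i$ are unique.
For $\mu_{k+1}<t<\mu_k$ the space $\HH_t$ contains $s_1,\ldots,s_k$ and $\rho(t)=k$. Thus, $E^k$ is the subbundle generically
spanned by $\HH_t$, so it is measurable and stationary. This proves (i). Part (ii) follows from Lemma
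\ref{reg-lem}(ii).
\qed

\medskip

Let us deduce a statement in the usual form of the Oseledets theorem. For a vector $v$ in the fiber of $E_\om$ at $0$ set
$$|v|_T^2=\inf\{m_T(|s|^2):s(0)=v\},$$
where $s$ runs over holomorphic sections near the disc $\psi\le T$. This is a Hermitian norm. It takes the place of the norm
of $v$ transported for time $T$.

\begin{cor}\label{vector-cor}
Almost surely for every $v\ne0$ one has
$$\lim_{T\to\infty}\frac1T\log|v|^2_T=-\mu_k,$$
where $E^k$ is the smallest term of the filtration that contains $v$ (we set $E^r=E$).
\end{cor}

\begin{proof}
If $\sum_{i\le j}c_is_i(0)=0$ with $c_j\ne0$, replace $s_j$ by $z^{-1}\sum_{i\le j}c_is_i$. This preserves \eqref{choice} and
lowers the order of $\Delta$ at $0$. So we can assume that $\Delta(0)\ne0$. Let $G_T$ be the Gram matrix of the vectors
$e^{\mu_iT/2}s_i(0)$ for $|\cdot|_T$. It is enough to prove that $\|\log G_T\|=o(T)$.

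On the circle $\psi=T$ consider $u=\log(1+e^{\mu_iT}|s_i|^2)$. Choose a polynomial $q$ with $q(0)=0$ and
$|2\operatorname{Re}q+m_T(u)-u|\le1$. Using the section $e^{-q}s_i$ we get
$e^{\mu_iT}|s_i(0)|^2_T\le\exp(m_T(u)+1)$. Hence, $\log^+\|G_T\|=o(T)$ by \eqref{upper}.

Next, for any holomorphic sections $f_1,\ldots,f_r$ the inequalities of Hadamard and Jensen give
$$\sum_i\log m_T(|f_i|^2)\ge\log|\det(f_i(0))|^2-m_T(\phi_E).$$
Take for the $f_i$ almost minimal extensions of an orthonormal basis for $|\cdot|_T$. We find that the form $|\cdot|^2_T$ has
determinant at least $\exp(-m_T(\phi_E))$ in the standard basis. By \eqref{sum}, this gives $\log\det G_T\ge-o(T)$. It remains
to apply \eqref{matrix}.
\end{proof}

\subsection{Proof of Theorem \ref{dim-thm}}

The first formula is Corollary \ref{twist-cor}(i) for $t=\theta+g-1$. Since $m_T(w)=o(T)$, a regular system for $E'$ is also a
regular system for $E^*$. So by \eqref{sum} the exponents of $E^*$ are the numbers $-\mu_i$. Now the second formula follows
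from the first one applied to $E(-\theta)^*\otimes K_S=E^*(\theta+2g-2)$.
\qed

\medskip

Since the tensor product of regular systems is regular, we also get the following result.

\begin{cor}
If integrable stationary bundles $E$ and $F$ over $\Omega$ have exponents $(\mu_i)$ and $(\la_j)$ then $E^*$ has exponents
$(-\mu_i)$ and $E\otimes F$ has exponents $(\mu_i+\la_j)$.
\end{cor}

\begin{rem}
Let $E^{>\theta}$ be the term of the filtration corresponding to the exponents $>\theta$. By Lemma \ref{reg-lem}(i), every
stationary holomorphic map $f:E\to F$ with tame $\log^+\|f\|$ sends $E^{>\theta}$ to $F^{>\theta}$. Being spanned by a
space $\HH_t$, the subbundle $E^{>\theta}$ is also preserved by any larger discrete group of holomorphic isometries of $S$ that acts
on $\Omega$ and $E$, including groups with torsion. For $g=1$ Theorem \ref{dim-thm} says that $h^0(E(-\theta))$ and
$-h^1(E(-\theta))$ are the values of $\deg-\theta\rk$ on $E^{>\theta}$ and $E/E^{>\theta}$. So this is the analogue of the
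torsion pair used in \cite{P2}.
\end{rem}

\subsection{Proof of Theorem \ref{iid-thm}}

Let $\tilde U\subset S$ be a lift of $U$. For $\om=(y_\ga)\in Y^\Ga$ the bundle $E_\om$ is the pull-back of $V_{y_\ga}$ near
$\ga\tilde U$. On the connected open set $S_0=S\setminus\Ga\tilde U$ it is the pull-back of $V$.

A common subbundle $W$ gives a stationary subbundle $F\subset E$, glued from the $W_{y_\ga}$. We claim that
\begin{equation}\label{common-deg}
\langle c_F\rangle=\int_Y\deg W_y\,d\nu(y).
\end{equation}
We are free to choose $Q$ containing a neighborhood of $\tilde U$, and $\kappa$ with such small support that $\chi=1_Q*\kappa$
equals $1$ near $\tilde U$. The translates of $\chi$ form a partition of unity, so $\chi$ vanishes near all other lifts of $U$.
Thus, near the support of $\chi$ the bundle $F_\om$ is the pull-back of $W_{y_1}$, where $1\in\Ga$ is the identity. Since
$\Box\phi_F\,dA$ is the curvature current of $\det F$, we get
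$$\int_Qc_F\,dA=\int_S\phi_F\,\Box\chi\,dA=\deg W_{y_1}.$$
This proves \eqref{common-deg}, and shows that the integral there is defined in $[-\infty,\infty)$. By Lemma \ref{deg-lem}(ii) and
Theorem \ref{mainthm}(ii), it is at most $\mu_1+\ldots+\mu_k$, where $k=\rk W$.

It remains to show that every vertex of the polygon comes from a common subbundle. Let $\mu_k>\mu_{k+1}$. Consider the
restriction of $E^k_\om$ to $S_0$, which is a random subbundle of a fixed bundle. If $\om$ and $\om'$ differ in finitely many
coordinates then $E_\om$ and $E_{\om'}$ coincide outside a compact set. If both admit regular systems then by Lemma
\ref{reg-lem}(i) the subbundles $E^k_\om$ and $E^k_{\om'}$ coincide outside a compact disc, and hence on all of $S_0$ by the identity
theorem. By Kolmogorov's zero-one law, $E^k_\om|_{S_0}$ is almost surely independent of $\om$. By stationarity it is
$\Ga$-invariant, so it descends to a subbundle $W\subset V$. Near $\tilde U$ the subbundle $E^k_\om$ gives an extension of $W$ to
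$V_{y_1}$. Thus, $W$ is common, and the corresponding stationary subbundle is $E^k$. Finally, Lemmas \ref{deg-lem}(ii) and
\ref{reg-lem}(ii) show that \eqref{common-deg} equals $\mu_1+\ldots+\mu_k$ for this $W$.
\qed

\medskip

Taking $Y$ to be a point we see that the exponents of a pull-back from $X$ are the usual Harder--Narasimhan slopes.

\subsection{Random elementary transformations}

\begin{cor}\label{fock-cor}
Let $\Ga\subset\C$ be a lattice of covolume $1$, and let $(\ell_\ga)_{\ga\in\Ga}$ be independent nonzero linear forms on
$\C^r$ with law $\nu$. Set
$$\alpha_0=\inf_{0\ne W\subset\C^r}\frac{\nu\{\ell:\ell|_W\ne0\}}{\dim W},$$
where $W$ runs over linear subspaces. Consider entire functions $f:\C\to\C^r$ such that
$$\int_\C|f|^2e^{-\pi\alpha|z|^2}dA<\infty\quad\text{and}\quad\ell_\ga(f(\ga))=0\ \text{ for all }\ga\in\Ga.$$
If $\alpha>\alpha_0$ then almost surely there is a nonzero such function. If $\alpha\le\alpha_0$ then almost surely there is none.
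One has $\alpha_0=1/r$ if and only if $\nu(M)\le\dim M/r$ for every linear subspace $M\subset(\C^r)^*$.
\end{cor}

\begin{proof}
Let $x\in X$ be the origin, and let $V_\ell\subset\OO_X^r$ be the subsheaf of sections with $\ell(s(x))=0$. It is the direct sum of
$\ker\ell\otimes\OO_X$ and $(\ker\ell)^\perp\otimes\OO_X(-x)$. We equip it with a metric using a fixed metric on $\OO_X(-x)$ that is
standard outside a small disc $U$ around $x$. The resulting stationary bundle $E$ has bounded $\delta$. By the maximum
principle, the change of metric in the lifts of $U$ does not affect square integrability of holomorphic sections. So the
functions in question form the space $\HH(E(\alpha))$.

Common subbundles correspond to subbundles $W\subset\OO_X^r$. One has $\deg W_\ell=\deg W-1$ if $\ell$ is nonzero on the
fiber $W_x$, and $\deg W_\ell=\deg W$ otherwise. Also, $\deg W\le0$, with equality for the constant subbundle with the same fiber
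at $x$. Hence, Theorem \ref{iid-thm} gives $\mu_1=-\alpha_0$. The first two assertions now follow from Theorem
\ref{dim-thm} and ergodicity. The last one follows by taking for $M$ the annihilator of $W$.
\end{proof}

\begin{rem}
The sections in Theorem \ref{mainthm} cannot always be chosen to form a frame at every point. Let $M$ be a line bundle of degree
$2$ on an elliptic curve $X$ with origin $x$. For $0<y<1$ let $V_y\subset M\oplus M^{-1}$ consist of the sections $(f_1,f_2)$ with
$f_2(x)=yf_1(x)$ in fixed unit frames at $x$. Equip these bundles with metrics as above, so that $\delta$ is bounded, and choose $\nu$ with
$\int\log(1/y)\,d\nu=\infty$. Then $\deg E=-1$, while the subbundle coming from $M(-x)$ has degree $1$. Hence,
$\mu_2\le-2$, and this subbundle is $E^1$ by Lemma \ref{reg-lem}(ii). Suppose that a regular system $(s_1,s_2)$ is a frame, and
write $s_2=(f_1,f_2)$. Identify the pull-backs of $M^{\pm1}$ with $\OO(\pm2)$. By \eqref{gram}, $f_1$ and $f_2$ are entire functions
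of growth $\exp O(|z|^2)$. Since $f_2$ has no zeros, it is the exponential of a polynomial of degree $\le2$. The conditions at the
lattice points then force $\log(1/y_\ga)=O(|\ga|^2)$, which almost surely fails by the Borel--Cantelli lemma.
\end{rem}

\begin{thebibliography}{EKMZ}
\bibitem[AC]{AC} Y.~Aharonov, A.~Casher, {\it Ground state of a spin-$\frac12$ charged particle in a two-dimensional magnetic field},
Phys. Rev. A 19 (1979), 2461--2462.
\bibitem[A]{A} M.~F.~Atiyah, {\it Elliptic operators, discrete groups and von Neumann algebras}, Ast\'erisque 32--33 (1976), 43--72.
\bibitem[B]{B} {\it Mean dimension of Brody curves and the geometry of rational curves}, preprint arXiv:2612.29364.
\bibitem[BPS]{BPS} M.~A.~Barja, R.~Pardini, L.~Stoppino, {\it Linear systems on irregular varieties}, J. Inst. Math. Jussieu 19 (2020).
\bibitem[BER]{BER} J.-F.~Bony, N.~Espinoza, G.~Raikov, {\it Spectral properties of 2D Pauli operators with almost periodic
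electromagnetic fields}, arXiv:1801.01346.
\bibitem[CM]{CM} H.~Chen, A.~Moriwaki, {\it Arakelov geometry over adelic curves}, arXiv:1903.10798.
\bibitem[C]{C} A.~Connes, {\it Sur la th\'eorie non commutative de l'int\'egration}, in: Lecture Notes in Math. 725, Springer, 1979, 19--143.
\bibitem[DD]{DD} J.~Daniel, B.~Deroin, {\it Lyapunov exponents of the Brownian motion on a K\"ahler manifold}, arXiv:1702.02551.
\bibitem[EKMZ]{EKMZ} A.~Eskin, M.~Kontsevich, M.~M\"oller, A.~Zorich, {\it Lower bounds for Lyapunov exponents of flat bundles on
curves}, Geom. Topol. 22 (2018), 2299--2338.
\bibitem[FK]{FK} H.~Furstenberg, Y.~Kifer, {\it Random matrix products and measures on projective spaces}, Israel J. Math. 46 (1983), 12--32.
\bibitem[MNS]{MNS} G.~A.~Margulis, A.~Nevo, E.~M.~Stein, {\it Analogs of Wiener's ergodic theorems for semisimple Lie groups II},
Duke Math. J. 103 (2000), 233--259.
\bibitem[N]{N} V.-A.~Nguyen, {\it Oseledec multiplicative ergodic theorem for laminations}, arXiv:1403.7338.
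\bibitem[O]{O} V.~I.~Oseledets, {\it A multiplicative ergodic theorem}, Trans. Moscow Math. Soc. 19 (1968), 197--231.
\bibitem[P1]{P1} A.~Polishchuk, {\it Classification of holomorphic vector bundles on noncommutative two-tori}, arXiv:math/0308136.
\bibitem[P2]{P2} A.~Polishchuk, {\it Holomorphic bundles on 2-dimensional noncommutative toric orbifolds}, arXiv preprint, 2004.
\bibitem[PS]{PS} A.~Polishchuk, A.~Schwarz, {\it Categories of holomorphic vector bundles on noncommutative two-tori}, arXiv:math/0211262.
\bibitem[SW]{SW} K.~Seip, R.~Wallst\'en, {\it Density theorems for sampling and interpolation in the Bargmann--Fock space II},
J. Reine Angew. Math. 429 (1992), 107--113.
\bibitem[Sh]{Sh} M.~A.~Shubin, {\it $L^2$ Riemann--Roch theorem for elliptic operators}, Geom. Funct. Anal. 5 (1995), 482--527.
\bibitem[W]{W} N.~Wiener, {\it The ergodic theorem}, Duke Math. J. 5 (1939), 1--18.
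\end{thebibliography}

\end{document}
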